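\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\ID}{\mathbb{D}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
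\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\er}{er}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\title{Abel--Jacobi invariants of Hirzebruch--Zagier divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of the Gross--Kohnen--Zagier theorem for Hirzebruch--Zagier cycles. Given two elliptic newforms $f$ and $g$, the Hilbert modular surfaces of all real quadratic fields and all levels supply algebraic cycles for the motive $\Ad f\otimes g$. We show that their Abel--Jacobi invariants along the real analytic cycles lie on a single line modulo torsion. The same line contains the corresponding invariants of Gross--Kudla--Schoen cycles, and of special divisors on orthogonal Shimura varieties of any dimension. The proof identifies each invariant with a Fourier--Jacobi period in which the theta function has been replaced by a mock theta function. As an application, we describe the traces of cycle integrals of meromorphic Hilbert modular forms with cuspidal residues.
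\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

Let $F$ be a real quadratic field of discriminant $D$, and let
\[
V_F=\left\{\begin{pmatrix}a&\nu'\\ \nu&b\end{pmatrix}: a,b\in\Q,\ \nu\in F\right\},\qquad Q=-\det .
\]
For $z=(z_1,z_2)\in\IH^2$ put $M(z)=\left(\begin{smallmatrix}z_1z_2&z_1\\ z_2&1\end{smallmatrix}\right)$ and $q_z(\lambda)=(\lambda,M(z))$. In his work on the Doi--Naganuma lift, Zagier \cite{Za75} introduced the series
\begin{equation}\label{eq:omega}
\omega_{N,\phi}(z)=\sum_{\lambda\in V_F,\ Q(\lambda)=N}\phi(\lambda)\,q_z(\lambda)^{-k}\qquad (k\geq 3).
\end{equation}
Here we allow $\phi$ to be any rational combination of characteristic functions of lattice cosets. For $N>0$ these are Hilbert cusp forms, dual to real analytic cycles. For $N<0$ they have poles on Hirzebruch--Zagier divisors. Alfes, Depouilly, Kiefer, and Schwagenscheidt \cite{ADKS} integrated the latter forms along real analytic cycles and expressed the result through mock theta functions.

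On a modular curve, the analogous integrals \cite{ABS} are coordinates of Abel--Jacobi images of Heegner cycles. The basic structural result in that setting is the theorem of Gross, Kohnen, and Zagier \cite{GKZ}: in each newform component of the Jacobian, the traces of Heegner points coming from \emph{different} imaginary quadratic fields lie on one line. Our aim is to prove a theorem of this kind for Hirzebruch--Zagier divisors. Here it is the real quadratic field that varies, so the objects to be compared live on different varieties.

Let us state the results. Let $\cX$ be a Shimura variety for $\SO(V_F)$ of any neat level. It is a finite union of Hilbert modular surfaces. Let $W$ be the local system of rational harmonic polynomials $P$ of degree $k-2$ on $V_F$. For $N>0$ the $2$-forms
\begin{equation}\label{eq:etaintro}
\eta_{N,\phi}(P)=\frac{(k-1)N^{k-1}}{\pi}\,\mathrm{Im}\big(\omega_{N,\phi}(z)\,P(M(z))\,dz_1\wedge dz_2\big)
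\end{equation}
have rational periods, and $\sum_N\eta_{N,\phi}\,q^N$ is an elliptic cusp form of weight $k$. Given a newform $f$ of weight $k$, project this series to the span of the $\GL_2^+(\Q)$-translates of $f$. We let $\cR(f)$ be the $\Qb$-span of the resulting coefficients, for all $\phi$.

A Hirzebruch--Zagier divisor is the image of a modular or Shimura curve $\cZ\to\cX$. Let $\beta$ be a finite sum of $1$-cycles with coefficients in $W$ on such curves. Since $H_1(\cX,W)=0$, there is a $2$-chain $B$ in $\cX$ with boundary $\beta$. We put
\[
\AJ(\beta,\eta_{N,\phi})=\int_B\eta_{N,\phi}\ \in\ \R/\Q,
\]
and extend this bilinearly to a pairing with values in
\[
\IT=(\R/\Q)\otimes_\Q\Qb .
\]
These numbers are coordinates of the Abel--Jacobi image of the \emph{Hirzebruch--Zagier cycle} $\cZ\subset\cX\times\cZ$ studied in \cite{Liu,BF}. If $F$ is replaced by $\Q\times\Q$ and $\beta$ is assumed to bound, this cycle becomes the Gross--Kudla--Schoen cycle \cite{GK,GS}, and the numbers become iterated integrals as in \cite{DRS}.

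Let $g$ be a newform with trivial character. We say that $\beta$ is \emph{of type $g$} if almost all Hecke operators of the curves $\cZ$ act on its homology classes with the eigenvalues of $g$. The forms in $\cR(f)$ belong to the motive $\Ad f\otimes\chi_D$. So if $\beta$ is of type $g\otimes\chi_D$, then $\AJ(\beta,\eta)$ belongs to $\Ad f\otimes g$, which does not depend on $F$. The conjectures of Beilinson--Bloch and Gross--Kudla suggest that all these cycles span at most a line. We prove this for their invariants.

\begin{Theorem}\label{thm:intro}
Let $f$ be a newform of weight $k\geq3$, and let $g$ be a newform with trivial character and weight at most $2k-2$. There is an element $\mu(f,g)\in\IT$ such that
\[
\AJ(\beta,\eta)\in\Qb\cdot\mu(f,g)
\]
for every real quadratic field $F$, every level, every $\beta$ of type $g\otimes\chi_D$, and every $\eta\in\cR(f)$. The invariant is zero if $L(g\otimes\chi_D,s)$ vanishes at its centre. Both statements also hold for $F=\Q\times\Q$ and $D=1$, with the same $\mu(f,g)$.
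\end{Theorem}

There are no hypotheses on ramification or on the order of vanishing of $L(\Ad f\otimes g,s)$. In the body of the paper we include weight $2$ and treat every rational quadratic space of signature $(2,n)$. The cycles $\cZ\subset\cX\times\cZ$ are then the arithmetic Gan--Gross--Prasad cycles, and pairs $(\beta,\eta)$ of type $(f,g)$ are defined by theta lifts (Definition~\ref{def:type}). The line turns out to be independent of the dimension as well.

\begin{Theorem}[Theorem~\ref{thm:main}]
Let $f$ and $g$ be newforms of arbitrary weights at least $2$, where $g$ has trivial character. The Abel--Jacobi invariants of all pairs of type $(f,g)$, on all orthogonal Shimura varieties over $\Q$ of all dimensions $n\geq2$, lie in one subspace $\Qb\cdot\mu(f,g)$ of $\IT$.
\end{Theorem}

The same elements govern cycle integrals of meromorphic Hilbert modular forms. The forms in \cite{ADKS} have a fixed polar part of order $k$. We consider instead simple poles whose residues are elliptic cusp forms. Let $\mu_\C(f,g)\in\C$ represent the image of $\mu(f,g)$ under the multiplication map $\IT\to\C/\Qb$.

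\begin{Theorem}[Theorem~\ref{thm:mero}]
Let $\omega$ be a meromorphic Hilbert modular form of weight $k\geq3$ which vanishes at the cusps and is orthogonal to cusp forms. Suppose that it has simple poles along compact Hirzebruch--Zagier curves, with holomorphic residues of type $g\otimes\chi_D$. Let $\Omega$ be the $\Qb$-span of the periods of the residues. Then its traces along real analytic cycles that avoid the poles lie in
\[
\pi\Omega+\sum_f\mu_\C(f,g)\,\pi\Omega ,
\]
where $f$ runs over newforms of weight $k$. They lie in $\pi\Omega$ if $L(g\otimes\chi_D,s)$ vanishes at its centre.
\end{Theorem}

The proof of Theorem~\ref{thm:intro} has four steps.
\begin{enumerate}
\item The series $\sum_N\eta_{N,\phi}q^N$ is the cuspidal projection of the Kudla--Millson theta form $\Theta$ (Proposition~\ref{prop:eta}). So we have to understand $\int_B\Theta$.
\item This integral is a mixed mock modular form (Theorem~\ref{thm:chain}). Its holomorphic part has rational coefficients. Its non-holomorphic part is a sum of Rankin--Cohen brackets $[h,\theta^-]$, where $h$ is a Shintani lift of $\beta$ and $\theta^-$ is the non-holomorphic Eichler integral of a unary theta function.
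\item Modulo rational cusp forms, the cuspidal projection depends only on the tensors $h\otimes\theta^-$. This defines a map $\Lambda$, the \emph{mock Fourier--Jacobi period}, which no longer refers to $\cX$ or $F$. We show that it is equivariant for the finite adelic metaplectic group (Proposition~\ref{prop:Lambda}).
\item By the uniqueness of local Fourier--Jacobi models, the $(f,g)$-component of $\Lambda$ is a multiple of a single intertwining map. The factor is $\mu(f,g)$.
\end{enumerate}

Several of these ideas have predecessors. For closed $B$, step (2) is the theorem of Kudla and Millson \cite{KM}, extended to local systems by Funke and Millson \cite{FM}. Funke and Kudla \cite{FK} integrated $\Theta$ over chains in the symmetric space bounded by special subspaces, and obtained completed indefinite theta series generalizing those of Zwegers \cite{Zw}. From \cite{ADKS} we take the idea of splitting the theta function along a special divisor and inserting the rational mock theta functions of Li and Schwagenscheidt \cite{LS}. The link between mock modular forms and periods of Heegner divisors is due to Bruinier and Ono \cite{BO}, and the use of local multiplicity one to compare cycles follows Yuan, Zhang, and Zhang \cite{YZZ}. With a holomorphic theta function in place of the mock one, $\Lambda$ is the period which Ichino \cite{Ic} related to the central value of $L(\Ad f\otimes g,s)$. For Gross--Kohnen--Zagier theorems concerning Heegner divisors in higher dimension and Heegner cycles of higher weight, see \cite{Bo,Xue,Du}. We know of no earlier comparison of the complex Abel--Jacobi invariants for $\Ad f\otimes g$ across different real quadratic fields.

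\subsection*{Outlook}
Our results fall short of the full Beilinson--Bloch prediction in two ways. First, they concern only the coordinates of the Abel--Jacobi image along real analytic cycles. In Theorem~\ref{thm:intro} the real points of the intermediate Jacobian of $\Ad f\otimes g$ have dimension three, and we control one of the three directions. We make no claim about the other two, or about Chow groups. Second, we do not determine when $\mu(f,g)\neq0$. One expects this to be governed by the central derivative of $L(\Ad f\otimes g,s)$, but a proof would require an irrationality statement for periods.

\subsection*{Outline of the paper}
Section~\ref{sec:modular} collects the facts we need about elliptic modular forms. Sections~\ref{sec:geometry} and~\ref{sec:theta} introduce the cycles and the theta form. We integrate the theta form over chains in Section~\ref{sec:chains} and construct the mock period in Section~\ref{sec:period}. The main theorem is proved in Section~\ref{sec:main} and applied to meromorphic forms in Section~\ref{sec:mero}.

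\section{Modular forms and mock theta functions}\label{sec:modular}

Throughout, $\tau=u+iv\in\IH$ and $q=e^{2\pi i\tau}$. For a rational vector space $V$ we write $\cS(V)$ for the locally constant, compactly supported functions $V\otimes\Af\to\Q$.

\subsection{Rational structures}
Let $\Gt$ be the inverse image of $\SL_2(\Q)$ in $\Mp_2(\R)$. It is generated by $\Mp_2(\Z)$ and the dilations $\tau\mapsto r^2\tau$ with $r\in\Q_{>0}$, and it is dense in $\Mp_2(\Af)$. We call a smooth function \emph{modular of weight $k\in\frac12\Z$} if a congruence subgroup fixes it under the slash action. Let $M_k\supset S_k$ be the holomorphic modular forms and cusp forms of all congruence levels. These are smooth representations of $\Mp_2(\Af)$. For a field $R\subset\C$, let $M_k(R)$ and $S_k(R)$ consist of the forms whose expansion at $\infty$ has coefficients in $R$.

If $\Phi$ is modular of weight $k$ and of moderate growth, let $\pr\Phi\in S_k$ be the cusp form with the same Petersson products against cusp forms. The map $\pr$ commutes with $\Gt$, with $\tau\mapsto m\tau$ for $m\in\Q_{>0}$, and with $\Phi\mapsto\overline{\Phi(-\overline\tau)}$.

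For an even lattice $L$, let $M^!_{k,L}\supset M_{k,L}\supset S_{k,L}$ be the usual spaces of vector-valued forms for the Weil representation $\rho_L$. By McGraw \cite{Mc}, they have bases with rational Fourier coefficients.

\begin{Lemma}\label{lem:rational}
The components of the rational forms in the spaces $M_{k,L}$ span $M_k(\Q)$ over $\Q$ and $M_k$ over $\C$. The same holds for cusp forms. In particular, $\Gt$ preserves $M_k(\Qb)$ and $S_k(\Qb)$. For $k\geq2$ we have $\pr M_k(\Q)=S_k(\Q)$.
\end{Lemma}

\begin{proof}
For the sum of two hyperbolic planes rescaled by $N$, the Weil representation is the permutation representation on $M_2(\Z/N\Z)$. It contains the regular representation of $\SL_2(\Z/N\Z)$. After adding the lattice $A_1$ if necessary, we see that every irreducible congruence representation of $\Mp_2(\Z)$ occurs in some $\rho_L$. McGraw's theorem now gives the statements over $\C$, and those over $\Q$ follow by linear algebra.

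For the last assertion, take a large prime $p$ congruent to $1$ modulo the level. The Hecke operator at $p$ preserves rationality. It acts on the Eisenstein series by an integer which is not an eigenvalue on cusp forms. So $\pr$ is a rational polynomial in this operator.
\end{proof}

\subsection{Packets}
For a newform $f$ of weight $k\geq2$, let $S(f)\subset S_k$ be the span of its $\GL_2^+(\Q)$-translates. For a newform $g$ of weight $2\kappa-1\geq 2$ with trivial character, let $\widetilde S(g)\subset S_\kappa$ be its Shimura correspondent at all levels. More precisely, this is the sum of the irreducible subrepresentations which at almost all primes are the local theta lifts of $g$ for the ternary form $b^2-ac$. We call the spaces $S(f)$ and $\widetilde S(g)$ \emph{packets}. We use the following results of Labesse--Langlands and Ramakrishnan \cite{LL,Ra} in integral weight, and of Waldspurger \cite{Wa80,Wa91} in half-integral weight.
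\begin{itemize}
\item A packet is a multiplicity-free sum of irreducible representations $\otimes'_p\sigma_p$, where each $\sigma_p$ lies in a fixed local $L$-packet. These $L$-packets are tempered, by the Ramanujan conjecture for holomorphic newforms.
\item A packet contains all holomorphic forms which have its Hecke eigenvalues at almost all primes. So a packet $\ff$ and the projection $\pr_\ff$ onto it are defined over $\Qb$.
\item For $m\in\Q_{>0}$ put $\ff^{(m)}=\{h(\tau/m):h\in\ff\}$. Then $S(f)^{(m)}=S(f)$ and $\widetilde S(g)^{(m)}=\widetilde S(g\otimes\chi_m)$.
\end{itemize}

Let $\varpi=\otimes'_p\varpi_p$ be the Weil representation of $\Mp_2(\Af)$ for the quadratic space $(\Q,-t^2)$.

\begin{Proposition}\label{prop:multone}
Let $\fh$ and $\ff$ be packets, one of integral and one of half-integral weight. Then $\dim\Hom_{\Gt}(\fh\otimes\varpi,\ff)\leq1$.
\end{Proposition}

\begin{proof}
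Let $\sigma_p$ and $\widetilde\sigma_p$ run over tempered $L$-packets of $\SL_2(\Q_p)$ and $\Mp_2(\Q_p)$. Then
\begin{equation}\label{eq:ggp}
\sum_{\sigma_p,\widetilde\sigma_p}\dim\Hom_{\Mp_2(\Q_p)}(\sigma_p\otimes\widetilde\sigma_p\otimes\varpi_p,\C)\leq1 .
\end{equation}
Each term is at most one by Sun \cite{Sun}, and at most one term is non-zero by Atobe \cite[Theorem~1.3(1)]{At}. We need only the uniqueness part of Atobe's theorem, and only in rank one. There the seesaw argument of \cite{At} reduces it to the known case of $\SO(3)\times\SO(4)$.

By density, a $\Gt$-map is an $\Mp_2(\Af)$-map. For irreducible $\sigma\subset\fh$ and $\sigma'\subset\ff$, a map $\sigma\otimes\varpi\to\sigma'$ is an invariant functional on $\sigma\otimes\sigma'^\vee\otimes\varpi$. The contragredients of the members of an $L$-packet form an $L$-packet. By \eqref{eq:ggp}, such a functional is unique up to a scalar, and if it is non-zero then all local components of $\sigma$ and $\sigma'$ are determined. As $\fh$ and $\ff$ are multiplicity-free, at most one pair $(\sigma,\sigma')$ contributes.
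\end{proof}

\subsection{Rankin--Cohen brackets}
For smooth functions $h_1,h_2$ of weights $\kappa,\kappa'>0$ we use the normalization
\begin{equation}\label{eq:RC}
[h_1,h_2]_\nu=\sum_{r+s=\nu}c_{r,s}\,h_1^{(r)}h_2^{(s)},\qquad c_{r,s}=\frac{(-1)^r}{r!\,s!\,(\kappa)_r(\kappa')_s},
\end{equation}
where $h^{(r)}=(\frac{1}{2\pi i}\partial_\tau)^rh$ and $(\kappa)_r$ is the rising factorial. Let $\delta=\frac1{2\pi i}\partial_\tau-\frac{\kappa}{4\pi v}$ be the raising operator in weight $\kappa$. The sum \eqref{eq:RC} is unchanged if the derivatives are replaced by iterates of $\delta$ \cite[Section~5.2]{Za08}. Hence the bracket commutes with the slash action and has weight $\kappa+\kappa'+2\nu$.

\subsection{Mock theta functions}
Put $\er(x)=\int_0^xe^{-\pi y^2}dy$. We have
\begin{equation}\label{eq:erbound}
|\er(x)-\tfrac12\sgn x|\leq\tfrac12e^{-\pi x^2}.
\end{equation}
For $\epsilon\in\{0,1\}$ and $\phi\in\cS(\Q)$ define
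\begin{equation}\label{eq:thetaminus}
\theta^-_\epsilon(\tau,\phi)=\sum_{t\in\Q}\phi(t)\left[\Big(t+\frac{\partial_t}{8\pi v}\Big)^{\epsilon}\Big(\er(2\sqrt v\,t)-\tfrac12\sgn t\Big)\right]q^{-t^2},
\end{equation}
where $\sgn t$ is treated as a constant when differentiating. With $\xi_\kappa=2iv^\kappa\overline{\partial_{\overline\tau}}$ one computes
\begin{equation}\label{eq:shadows}
\xi_{1/2}\theta_0^-=\sum_t\phi(t)\,t\,q^{t^2},\qquad \xi_{3/2}\theta_1^-=-\frac1{8\pi}\sum_t\phi(t)\,q^{t^2}.
\end{equation}
So $\theta^-_\epsilon$ is the non-holomorphic part of any harmonic Maass form of weight $\epsilon+\frac12$ with this shadow.

Let $\cU_\epsilon(\Q)$ be the space of the functions \eqref{eq:thetaminus}, and let $\cU_\epsilon(\Qb)\subset\cU_\epsilon$ be its extensions to $\Qb$ and $\C$. The lowering operator is injective on $\cU_\epsilon$. By \eqref{eq:shadows}, it identifies $\cU_\epsilon$ with a quotient of $\varpi$. This defines an action of $\Gt$ on $\cU_\epsilon$, for which taking the non-holomorphic part of a harmonic Maass form is equivariant.

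We need the following case of \cite[Theorem~1.1]{LS}.

\begin{Theorem}[Li--Schwagenscheidt]\label{thm:LS}
For every integer $r\geq1$ there is a harmonic Maass form $\widetilde{\boldsymbol\theta}$ of weight $\epsilon+\frac12$ for the Weil representation of $L_r=(\Z,-r^2x^2)$ with the following properties. Its holomorphic part has rational coefficients. The non-holomorphic part of its component $b\in\Z/2r^2\Z$ is $\theta^-_\epsilon(\tau,\phi_b)$, where $\phi_b$ is the characteristic function of $\frac b{2r}+r\widehat\Z$.
\end{Theorem}

As $r$ and $b$ vary, the functions $\phi_b$ span $\cS(\Q)$.

\section{Orthogonal Shimura varieties and their cycles}\label{sec:geometry}

\subsection{The Grassmannian model}
Let $(V,Q)$ be a rational quadratic space of signature $(2,n)$ with $n\geq1$, and write $(\lambda,\lambda)=2Q(\lambda)$. Let $\ID$ be the space of positive planes $z\subset V_\R$. We write $z\otimes\C=\C M\oplus\C\overline M$, with an isotropic vector $M=M(z)$ depending holomorphically on $z$, and put $q_z(\lambda)=(\lambda,M)$.

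Let $G=\SO(V)$, and let $G(\Q)^+$ be the rational points of the identity component of $G(\R)$. For a neat compact open subgroup $K\subset G(\Af)$ we put
\[
\cX=G(\Q)^+\bs\,\ID\times G(\Af)/K .
\]
Fix $\ell\geq0$, and let $W$ be the space of rational harmonic polynomials on $V$ that are homogeneous of degree $\ell$. We set
\[
k=\ell+1+n/2 .
\]
A \emph{chain} with coefficients in $W$ is a finite sum of tensors $c\otimes aK\otimes P$, taken modulo $G(\Q)^+$. Here $c$ is a smooth simplex in $\ID$, $a\in G(\Af)$, and $P\in W$. Differential forms with values in $W^\vee$ can be integrated over such chains.

\subsection{Real analytic and algebraic cycles}
Let $E\to\ID$ be the vector bundle with fibres $z^\perp$. We give it the metric $|x|^2=-2(x,x)$, the connection $\nabla$ defined by orthogonal projection, and an orientation. It descends to $\cX$. Each $\lambda\in V_\R$ defines a section $s_\lambda(z)=\lambda_{z^\perp}$. For $Q(\lambda)>0$ this section vanishes transversally along the \emph{real analytic cycle}
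\[
C_\lambda=\{z\in\ID:\lambda\in z\},
\]
which is thereby an oriented manifold of real dimension $n$.

Now let $n\geq2$ and $X\in V$ with $Q(X)=-m<0$. Put $V'=X^\perp$ and $H=\SO(V')$. The \emph{algebraic cycle} $T_X=\{z\in\ID: z\perp X\}$ is the symmetric space of $V'$. For $a\in G(\Af)$ we obtain a \emph{special divisor}
\[
\cZ=H(\Q)^+\bs\, T_X\times H(\Af)/K_a\longrightarrow\cX,\qquad (z,b)\mapsto(z,ba),
\]
where $K_a=H(\Af)\cap aKa^{-1}$. Objects attached to $V'$ are marked with a prime. Over $T_X$ we have a splitting $E=\R X\oplus E'$ which respects the connection, and we use it to orient $E'$.

\begin{Definition}
A \emph{special boundary} is a finite family $\beta=(\beta_i)$ of $(n-1)$-cycles with coefficients in $W$ on special divisors $\cZ_i$, whose images in $\cX$ add up to the boundary of an $n$-chain $B$. For a real closed $W^\vee$-valued $n$-form $\eta$ with rational periods, the \emph{Abel--Jacobi invariant} is
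\[
\AJ(\beta,\eta)=\int_B\eta\ \in\R/\Q .
\]
After extending scalars to $\Qb$ in both variables, it takes values in $\IT$.
\end{Definition}

This is independent of $B$. If $\eta$ has type $(n,0)+(0,n)$, it vanishes on the $\cZ_i$, and then $\AJ(\beta,\eta)$ depends only on the homology classes of the $\beta_i$.

\section{The Kudla--Millson theta form}\label{sec:theta}

\subsection{Differential operators}
Consider a real quadratic space of dimension $d$, with Euler operator $\cE$ and with the Laplacian $\Delta$ of the bilinear form. We say that a family of functions $p_v(\lambda)=v^{-j/2}p(\sqrt v\lambda)$ has \emph{weight $j+d/2$} if
\[
(\cE-\Delta/4\pi)\,p=jp .
\]
If moreover $pe^{-2\pi Q}$ is a Schwartz function, then $\sum_\lambda\phi(\lambda)p_v(\lambda)q^{Q(\lambda)}$ is modular of that weight and of moderate growth, by Vign\'eras \cite{Vi}. For a vector $w$ put
\[
\cD_w=(w,\lambda)-\frac1{4\pi v}\partial_w .
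\]
These operators commute. For a polynomial $P$ we define $P(\cD)$ by substituting $\cD_w$ for the linear form $(w,\cdot)$.

\begin{Lemma}\label{lem:raising}
The operators $\cD_w$ raise the weight by one. If $p_v$ has weight $\kappa=j+d/2$, then
\[
\big(Q(\cD)p_v\big)\,q^{Q(\lambda)}=\delta\big(p_v\,q^{Q(\lambda)}\big).
\]
\end{Lemma}

\begin{proof}
For $v=1$ we have $[\cE-\Delta/4\pi,\cD_w]=\cD_w$, which gives the first claim. For the second, expand
\[
Q(\cD)=Q-\frac{\cE+d/2}{4\pi v}+\frac{\Delta}{32\pi^2v^2},
\]
and use $\Delta p_v=4\pi v(\cE-j)p_v$ and $2v\,\partial_vp_v=(\cE-j)p_v$. Both sides become $q^{Q(\lambda)}$ times $Qp_v-\frac1{8\pi v}(\cE+d+j)p_v$.
\end{proof}

\subsection{The theta form and its cuspidal projection}
Let $U$ be the Mathai--Quillen Thom form \cite{MQ} on the total space of $E$. It is closed and invariant, it has fibre integral one, and it is $e^{-\pi|x|^2}$ times a form which is polynomial along the fibres. Over $T_X$ we have
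\begin{equation}\label{eq:Usplit}
U=e^{-\pi x^2}dx\wedge U'=d\big(\er(x)\,U'\big),
\end{equation}
where now $x=2\sqrt m\,t$ is the coordinate of $tX$. Put $\varphi_v(\lambda)=s_{\sqrt v\lambda}^*U$.

Let $\Pi_z(\lambda)$ be the wedge product of the $n$ components of $\nabla s_\lambda$ at $z$ in an oriented orthonormal frame. It is a homogeneous polynomial of degree $n$ in $\lambda_z$, with values in $n$-forms. By Branchereau \cite{Br}, the form $e^{-2\pi Q}\varphi_1$ is the Kudla--Millson form, suitably normalized. That is,
\begin{equation}\label{eq:KM}
\varphi_v(\lambda)=v^{n/2}\,\Pi_z(\cD)\,e^{-\pi v|s_\lambda(z)|^2}.
\end{equation}
The family $v^{n/2}e^{-\pi v|s_\lambda(z)|^2}$ has weight $1-n/2$, so $\varphi_v$ has weight $1+n/2$.

For $\phi\in\cS(V)^K$ we define the $W^\vee$-valued $n$-form $\Theta(\tau,\phi)$ on $\cX$ by
\[
\Theta(\tau,\phi)(z,a;P)=\sum_{\lambda\in V}\phi(a^{-1}\lambda)\,\big(P(\cD)\varphi_v\big)(\lambda)\,q^{Q(\lambda)} .
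\]
It is closed, and it is modular of weight $k$ in $\tau$. By \cite{KM,FM}, for every $n$-cycle $B$ we have
\begin{equation}\label{eq:closed}
\int_B\Theta(\tau,\phi)\in M_k(\Q).
\end{equation}
The proof of Theorem~\ref{thm:chain} below, with the boundary terms omitted, also shows this.

For $n\geq 2$ we define forms $\eta_{N,\phi}$ by
\[
\pr\Theta(\tau,\phi)=\sum_{N>0}\eta_{N,\phi}\,q^N .
\]

\begin{Proposition}\label{prop:eta}
The forms $\eta_{N,\phi}$ are real, closed, and of type $(n,0)+(0,n)$, and they have rational periods. If $\ell\geq1$, then
\[
\eta_{N,\phi}(z,a;P)=\frac{2N^{k-1}\Gamma(n+\ell)}{(4\pi)^{n/2}\Gamma(k-1)}\,\mathrm{Re}\Big(P(M)\,\Pi_z(M)\sum_{Q(\lambda)=N}\frac{\phi(a^{-1}\lambda)}{q_z(\lambda)^{n+\ell}}\Big).
\]
\end{Proposition}

\begin{proof}
The forms are real and closed because the Fourier coefficients of $\Theta$ are. Their periods are rational by \eqref{eq:closed} and Lemma~\ref{lem:rational}.

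Fix $z$. For $w\in z^\perp$ the operator $\cD_w$ kills the Gaussian in \eqref{eq:KM}. So only the restriction of $P\,\Pi_z$ to the plane $z$ matters. By Lemma~\ref{lem:raising}, multiples of $Q|_z$ contribute terms in the image of $\delta$, and $\pr$ kills these. Write $\lambda_z=\alpha M+\overline\alpha\overline M$, where $\alpha=\overline{q_z(\lambda)}/(M,\overline M)$. Since $Q|_z=(M,\overline M)\alpha\overline\alpha$, we may replace $P\,\Pi_z$ by
\[
2\,\mathrm{Re}\big(\alpha^{n+\ell}P(M)\Pi_z(M)\big).
\]
As $M$ is isotropic, the corresponding operator acts on the Gaussian by multiplication. The identity $\nabla s_\lambda=-\alpha\,(dM)_{z^\perp}-\overline\alpha\,(d\overline M)_{z^\perp}$ shows that $\Pi_z(M)$ has type $(n,0)$. This proves the claim about the type.

Let $\ell\geq1$, so that $k>2$. The $N$-th coefficient of $\pr\sum c_N(v)q^N$ is
\[
\frac{(4\pi N)^{k-1}}{\Gamma(k-1)}\int_0^\infty c_N(v)\,e^{-4\pi Nv}v^{k-2}dv .
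\]
The formula follows from $N+\frac14|s_\lambda|^2=Q(\lambda_z)=\alpha\,q_z(\lambda)$. The sum converges absolutely since $n+\ell>n$.
\end{proof}

For $V=V_F$, a computation at $z=(i,i)$ gives $\Pi_z(M)=\mp2i\,dz_1\wedge dz_2$, the sign depending on the orientation of $E$. With the upper sign we recover \eqref{eq:etaintro}.

Let $\cR$ be the $\Q$-span of all $\eta_{N,\phi}$, so that $\pr\Theta(\tau,\phi)\in S_k(\Q)\otimes\cR$. For a packet $\ff\subset S_k$, let $\cR(\ff)\subset\cR\otimes\Qb$ be the span of the Fourier coefficients of all the series $\pr_\ff\pr\Theta(\tau,\phi)$. We write $\cR(f)=\cR(S(f))$.

\section{Integrals of the theta form over chains}\label{sec:chains}

From now on $n\geq2$, and hence $k\geq2$. In this section we integrate $\Theta$ over a chain whose boundary lies on special divisors.

\subsection{Splitting along a special divisor}
Fix a special divisor $\cZ$, given by $X$ and $a$, and write $\lambda=\lambda'+tX$. For $0\leq j\leq\ell$ define $\epsilon\in\{0,1\}$, $\nu$, and $\kappa$ by
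\[
\ell-j=\epsilon+2\nu,\qquad\kappa=j+\tfrac{n+1}2,\qquad\text{so that}\qquad k=\kappa+\big(\epsilon+\tfrac12\big)+2\nu .
\]

\begin{Lemma}\label{lem:branch}
Every $P\in W$ can be written uniquely as
\[
P(\lambda'+tX)=\sum_{j=0}^\ell P_j(\lambda')\,t^\epsilon\sum_{r+s=\nu}c_{r,s}\,Q(\lambda')^r\,Q(tX)^s,
\]
where $P_j$ is a rational harmonic polynomial of degree $j$ on $V'$, and the $c_{r,s}$ are the constants in \eqref{eq:RC} for the weights $\kappa$ and $\epsilon+\frac12$.
\end{Lemma}

\begin{proof}
Expand $P$ into harmonic polynomials times powers of $Q$ on each of the two summands. We have $\Delta(Q^rP_j)=2r(r+\kappa-1)Q^{r-1}P_j$ on $V'$, and likewise on $\Q X$. The condition $\Delta P=0$ is therefore the recursion
\[
(r+1)(r+\kappa)\,c_{r+1,s}+(s+1)(s+\epsilon+\tfrac12)\,c_{r,s+1}=0 .\qedhere
\]
\end{proof}

The maps $P\mapsto P_j$ commute with $H$. So an $(n-1)$-cycle $\beta$ on $\cZ$ has components $\beta^{(j)}$. For $\phi'\in\cS(V')^{K_a}$, formula \eqref{eq:closed} for $V'$ gives
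\begin{equation}\label{eq:lift}
h_j(\tau;\beta,\phi'):=\int_{\beta^{(j)}}\Theta'(\tau,\phi')\ \in M_\kappa(\Q).
\end{equation}
Given $\phi\in\cS(V)^K$, we choose a finite decomposition
\[
\phi\big(a^{-1}(\lambda'+tX)\big)=\sum_e\phi'_e(\lambda')\,\phi''_e(t)
\]
with $K_a$-invariant functions $\phi'_e$. We put
\begin{equation}\label{eq:Idef}
I^-(\tau;\beta,\phi)=\sum_{j,e}\big[h_j(\tau;\beta,\phi'_e),\ \theta^-_\epsilon(m\tau,\phi''_e)\big]_\nu .
\end{equation}

\subsection{The integral as a mixed mock modular form}

\begin{Theorem}\label{thm:chain}
Let $(\beta_i)$ be a special boundary, bounding the chain $B$. Then
\[
\int_B\Theta(\tau,\phi)=\sum_{N\geq0}J_N\,q^N+\sum_iI^-(\tau;\beta_i,\phi)
\]
with rational numbers $J_N$. If $\ell\geq1$, then $J_0=0$.
\end{Theorem}

\begin{proof}
\emph{Step 1: the boundary terms.} For $\sigma\in\{0,\pm1\}$ consider the $(n-1)$-form
\[
\zeta^\sigma_v(\lambda)=\big(\er(2\sqrt{mv}\,t)-\sigma/2\big)\,\varphi'_v(\lambda')
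\]
on $T_X$. The first factor is a family of weight $\frac12$ on the line $\R X$, and $t(\cD)=t+\frac1{8\pi mv}\partial_t$. Whenever we sum over $\lambda$, we first differentiate with $\sigma$ fixed and then set $\sigma=\sgn t$. This rule is invariant under $H$.

Insert Lemma~\ref{lem:branch} into $P(\cD)\zeta^\sigma_v$. By Lemma~\ref{lem:raising}, the powers of $Q(\lambda')$ and $Q(tX)$ become iterated raising operators on the two factors. Comparing with \eqref{eq:RC} and \eqref{eq:thetaminus}, we find
\[
I^-(\tau;\beta_i,\phi)=\int_{\beta_i}\sum_\lambda\phi(\lambda)\,\big(P(\cD)\zeta^\sigma_v\big)(\lambda)\,q^{Q(\lambda)} .
\]
Here and below we suppress the adelic variable.

Fix $N\in\Q$. Let $\alpha$ and $\alpha'$ be forms on $\ID$ and on the $T_{X_i}$ which depend equivariantly on $(\lambda,P)$. We put
\[
\langle\alpha,\alpha'\rangle=\int_B\sum_{Q(\lambda)=N}\phi(\lambda)\,\alpha-\sum_i\int_{\beta_i}\sum_{Q(\lambda)=N}\phi(\lambda)\,\alpha' .
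\]
All forms below have Gaussian decay in $|s_\lambda|$, by \eqref{eq:erbound}. Since $Q(\lambda_z)=N+\frac14|s_\lambda|^2$, the sums and their derivatives converge uniformly on compact sets. By Stokes' theorem, the pairing vanishes on the coboundaries
\[
\mathbf d(\psi,\psi')=(d\psi,\ \psi|_{T_X}-d\psi').
\]
We have to show that $J_N(v):=\langle P(\cD)\varphi_v,P(\cD)\zeta_v^\sigma\rangle$ is a rational constant.

\emph{Step 2: removing the derivatives.} Pull back $U$ and $(\er(x)-\sigma/2)U'$ under $(z,\lambda)\mapsto s_{\sqrt v\lambda}(z)$ to forms $\widehat\varphi$ on $\ID\times V_\R$ and $\widehat\zeta$ on $T_X\times V_\R$. Then $\widehat\varphi$ is closed, and $d\widehat\zeta=\widehat\varphi$ on $T_X\times V_\R$ by \eqref{eq:Usplit}. Let $\iota_w$ be contraction with $w\in V_\R$. Cartan's formula, restricted to the slices where $\lambda$ is constant, gives
\begin{equation}\label{eq:cartan}
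\partial_w(\varphi_v,\zeta^\sigma_v)=\mathbf d\big(\iota_w\widehat\varphi,\ -\iota_w\widehat\zeta\big).
\end{equation}
Let $\partial_b$ and $\partial^b$ be the derivatives along a basis of $V$ and along its dual basis. For harmonic $P$ we have
\[
P(\cD)=\sum_{r\geq0}\frac{(-4\pi v)^{-r}}{r!}\sum_{b_1,\dots,b_r}(\partial^{b_1}\cdots\partial^{b_r}P)(\lambda)\ \partial_{b_1}\cdots\partial_{b_r}.
\]
Indeed, it suffices to check this for $P=(w,\cdot)^\ell$ with $w\in V_\C$ isotropic, and then $(w,\lambda)$ commutes with $\partial_w$. By \eqref{eq:cartan}, each term with $r\geq1$ is the coboundary of an equivariant pair. Therefore
\begin{equation}\label{eq:JN}
J_N(v)=\big\langle P(\lambda)\varphi_v,\ P(\lambda)\zeta^\sigma_v\big\rangle .
\end{equation}
On $(\varphi_v,\zeta_v^\sigma)$ we have $2v\,\partial_v=\cE$. So \eqref{eq:cartan} with $w=\lambda$ shows that $J_N(v)$ is independent of $v$.

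\emph{Step 3: rationality.} We interpret \eqref{eq:JN} on the total space of $E$ over $\cX$. The rule
\[
c\otimes P\longmapsto\sum_{Q(\lambda)=N}\phi(\lambda)P(\lambda)\,s_\lambda(c)
\]
is compatible with $G(\Q)^+$ and with boundaries. It sends $B$ to a locally finite chain in $E$ with rational coefficients.

For a simplex $c$ in $T_X$ consider the half-infinite prisms
\[
\rho^\pm_\lambda(c):[0,\infty)\times c\to E,\qquad(y,z)\mapsto s_\lambda(z)\pm yX,
\]
and put $\rho^0_\lambda=\frac12(\rho_\lambda^++\rho_\lambda^-)$. Let $U_v$ be the pullback of $U$ under multiplication by $\sqrt v$. Using \eqref{eq:Usplit}, we get
\[
\partial\rho^\sigma_\lambda(c)=-s_\lambda(c)-\rho^\sigma_\lambda(\partial c),\qquad\int_{\rho^\sigma_\lambda(c)}U_v=-\int_c\zeta^\sigma_v(\lambda).
\]
For each term $c\otimes P$ of each $\beta_i$, add $\sum_{Q(\lambda)=N}\phi(\lambda)P(\lambda)\rho_\lambda^{\sgn t}(c)$ to the image of $B$. Call the result $\Sigma_N$. The fibre norm increases along each prism, so $\Sigma_N$ is locally finite. It is a cycle, because the $\beta_i$ are cycles which add up to $\partial B$. It lies over a compact subset of $\cX$, and
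\[
J_N=\int_{\Sigma_N}U_v .
\]
Write $\Sigma_N=\Sigma^0+\Sigma^1$, where $\Sigma^0$ is a finite chain and $\Sigma^1$ is supported where the fibre norm is at least $1$. Let $v\to\infty$. The integral over $\Sigma^1$ tends to $0$. The integral over $\Sigma^0$ tends to the value of the Thom class on this relative cycle, which is rational.

Thus $J_N$ is the intersection number of $\Sigma_N$ with the zero section. If $Q(\lambda)\leq0$ and $\lambda\neq0$, then $s_\lambda$ has no zeros. Hence $J_N=0$ for $N<0$. For $\ell\geq1$ we have $P(0)=0$, and so also $J_0=0$.
\end{proof}

\section{The mock Fourier--Jacobi period}\label{sec:period}

This section involves no geometry. Fix $\kappa\in\frac12\Z_{>0}$, $\epsilon\in\{0,1\}$, and $\nu\geq0$ such that $k=\kappa+\epsilon+\frac12+2\nu\geq2$.

\begin{Definition}
Let $x=\sum h\otimes\theta^-\in M_\kappa(\Q)\otimes\cU_\epsilon(\Q)$. A \emph{completion} of $x$ is a modular function $\Phi$ of weight $k$ and moderate growth such that $\Phi-\sum[h,\theta^-]_\nu$ is a $q$-series with rational coefficients. The \emph{mock Fourier--Jacobi period} of $x$ is
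\[
\Lambda(x)=\pr\Phi\ \in\ S_k(\R)/S_k(\Q)=S_k(\Q)\otimes\R/\Q .
\]
\end{Definition}

Two completions differ by an element of $M_k(\Q)$. So $\Lambda(x)$ is independent of $\Phi$ by Lemma~\ref{lem:rational}.

\begin{Proposition}\label{prop:Lambda}
Every $x$ has a completion. The $\Qb$-linear extension
\[
\Lambda:M_\kappa(\Qb)\otimes_{\Qb}\cU_\epsilon(\Qb)\longrightarrow S_k(\Qb)\otimes_{\Qb}\IT
\]
is $\Gt$-equivariant, where $\Gt$ acts trivially on $\IT$.
\end{Proposition}

\begin{proof}
Let $\mathbf h=(h_c)\in M_{\kappa,L}$ have rational coefficients. Let $\widetilde{\boldsymbol\theta}$ be as in Theorem~\ref{thm:LS}, with non-holomorphic part $(\theta^-_b)$. By Lemma~\ref{lem:rational}, the tensors $h_c\otimes\theta_b^-$ obtained in this way span $M_\kappa(\Q)\otimes\cU_\epsilon(\Q)$.

The bracket $[\mathbf h,\widetilde{\boldsymbol\theta}]_\nu$ transforms with weight $k$ for $\rho_{L\oplus L_r}$. As $v\to\infty$, it is the sum of a bounded function and finitely many negative powers of $q$ with rational coefficients. By Serre duality \cite[Theorem~3.1]{Bo}, the obstructions to realizing these negative powers by a weakly holomorphic form are the cusp forms of weight $2-k\leq0$ for the dual representation. There are none. So there is $\mathbf G\in M^!_{k,L\oplus L_r}$ such that
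\[
\boldsymbol\Phi=[\mathbf h,\widetilde{\boldsymbol\theta}]_\nu-\mathbf G
\]
is bounded as $v\to\infty$. By McGraw's theorem we can choose $\mathbf G$ rational. The components of $\boldsymbol\Phi$ are then completions of the $h_c\otimes\theta^-_b$. This proves existence.

Applying McGraw's theorem again, we write $\pr\boldsymbol\Phi=\sum_ey_e\mathbf f_e$ with $y_e\in\R$ and rational forms $\mathbf f_e\in S_{k,L\oplus L_r}$. Then
\[
\big(\Lambda(h_c\otimes\theta_b^-)\big)_{c,b}=\sum_e\mathbf f_e\otimes y_e .
\]
Each $\mathbf f_e$ transforms under $\Mp_2(\Z)$ by the same matrices as the vector $(h_c\otimes\theta^-_b)_{c,b}$. So $\Lambda$ commutes with $\Mp_2(\Z)$.

Finally, let $y\in\Q_{>0}$. The substitution $\tau\mapsto y^2\tau$ preserves $M_\kappa(\Q)$ and $\cU_\epsilon(\Q)$. If $\Phi$ is a completion of $h\otimes\theta^-$, then $y^{2\nu}\Phi(y^2\tau)$ is a completion of $h(y^2\tau)\otimes\theta^-(y^2\tau)$. Since $k=\kappa+\epsilon+\frac12+2\nu$, this says that $\Lambda$ commutes with the dilations. These and $\Mp_2(\Z)$ generate $\Gt$.
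\end{proof}

Now let $f$ and $g$ be newforms of weights at least $2$, where $g$ has trivial character. Of the packets $S(f)$ and $\widetilde S(g)$, let $\ff$ be the one of larger weight $k$ and $\fh$ the one of smaller weight $\kappa$. Then $k\geq2$, and there are unique $\epsilon$ and $\nu$ as above.

\begin{Theorem}\label{thm:period}
There is $\mu(f,g)\in\IT$ such that, for all $x\in\fh(\Qb)\otimes\cU_\epsilon(\Qb)$, all Fourier coefficients of $\pr_\ff\Lambda(x)$ lie in $\Qb\cdot\mu(f,g)$.
\end{Theorem}

\begin{proof}
For each $\Qb$-linear functional $l$ on $\IT$, the map $\Lambda_l=(\pr_\ff\otimes l)\circ\Lambda$ is equivariant by Proposition~\ref{prop:Lambda}. Since $\cU_\epsilon$ is a quotient of $\varpi$, Proposition~\ref{prop:multone} shows that the restrictions of the $\Lambda_l$ to $\fh\otimes\cU_\epsilon$ span a space of dimension at most one. The restriction of $\Lambda_l$ vanishes exactly when $l$ kills all the Fourier coefficients in question. So these coefficients also span a space of dimension at most one.
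\end{proof}

\section{Abel--Jacobi invariants of special divisors}\label{sec:main}

We first give an explicit formula for the invariants in terms of the mock period.

\begin{Theorem}\label{thm:formula}
Let $\beta=(\beta_i)$ be a special boundary and $\phi\in\cS(V)^K$. With the notation of \eqref{eq:Idef} for each divisor $\cZ_i$, we have
\[
\sum_{N>0}\AJ(\beta,\eta_{N,\phi})\,q^N=\sum_{i,j,e}m_i^\nu\,\Lambda\Big(h_j(\,\cdot\,/m_i;\beta_i,\phi'_{i,e})\otimes\theta^-_\epsilon(\,\cdot\,,\phi''_{i,e})\Big)(m_i\tau).
\]
\end{Theorem}

\begin{proof}
Choose completions $\Phi_{i,j,e}$ of the tensors on the right. We have
\[
[h(\tau),\theta^-(m\tau)]_\nu=m^\nu\,[h(\,\cdot\,/m),\theta^-]_\nu(m\tau).
\]
So by Theorem~\ref{thm:chain}, the function
\[
\int_B\Theta(\tau,\phi)-\sum_{i,j,e}m_i^\nu\,\Phi_{i,j,e}(m_i\tau)
\]
is a $q$-series with rational coefficients. It is modular and of moderate growth, so it lies in $M_k(\Q)$. Now apply $\pr$ and Lemma~\ref{lem:rational}.
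\end{proof}

For a class $\beta\in H_{n-1}(\cZ,W)\otimes\Qb$ we call the forms $h_j(\tau/m;\beta,\phi')$, for all $j$ and $\phi'$, the \emph{Shintani lifts} of $\beta$. Up to scalars, they are its theta lifts for the space $(V',Q/m)$.

\begin{Definition}\label{def:type}
Let $\beta=(\beta_i)$ be a special boundary with coefficients in $\Qb$, and let $\eta\in\cR(\ff)$ for a packet $\ff$. The pair $(\beta,\eta)$ is \emph{of type $(f,g)$} if for each $i$ the following holds.
\begin{enumerate}
\item If $n$ is even, then $\ff^{(m_i)}=S(f)$ and the Shintani lifts of $\beta_i$ lie in $\widetilde S(g)$.
\item If $n$ is odd, then $\ff^{(m_i)}=\widetilde S(g)$ and the Shintani lifts of $\beta_i$ lie in $S(f)$.
\end{enumerate}
\end{Definition}

\begin{Remark}
The condition on $\beta_i$ can be read off from Hecke eigenvalues. If $\beta_i$ is an eigenclass for the spherical Hecke algebras of $H$ at almost all primes, then the unramified theta correspondence \cite[Chapter~5]{MVW} determines the Hecke eigenvalues of all its Shintani lifts. If $f$ and $g$ have weights $k_f$ and $k_g$, then non-zero lifts occur for even $n$ only when $k_g<2k_f$, and for odd $n$ only when $k_g\geq2k_f$.
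\end{Remark}

\begin{Theorem}\label{thm:main}
Let $V$ be any rational quadratic space of signature $(2,n)$ with $n\geq2$. Let the level $K$ and the degree $\ell$ be arbitrary. If $(\beta,\eta)$ is of type $(f,g)$, then
\[
\AJ(\beta,\eta)\in\Qb\cdot\mu(f,g).
\]
If the Shintani lifts of all $\beta_i$ vanish, then $\AJ(\beta,\eta)=0$ for all $\eta\in\cR\otimes\Qb$.
\end{Theorem}

\begin{proof}
Both sides of the formula in Theorem~\ref{thm:formula} are linear in $\beta$. So the formula holds in $S_k(\Qb)\otimes_{\Qb}\IT$ for $\beta$ with coefficients in $\Qb$. This gives the second statement.

For the first, apply $\pr_\ff$. On the left we obtain the invariants of a spanning set of $\cR(\ff)$, as $N$ and $\phi$ vary. On the right we use
\[
\pr_\ff\big(\Lambda(x)(m\tau)\big)=\big(\pr_{\ff^{(m)}}\Lambda(x)\big)(m\tau).
\]
Every non-zero term is then covered by Theorem~\ref{thm:period}.
\end{proof}

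\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Let $V$ be any space of signature $(2,2)$ whose quadratic form has determinant $D$ modulo squares. This includes $V_F$ and, for $D=1$, the split space. For a special divisor $\cZ$, the group $H$ is an inner form of $\mathrm{PGL}_2$.

A class of type $g\otimes\chi_D$ on $\cZ$ is Poincar\'e dual to a harmonic cusp form. This form comes from the Jacquet--Langlands transfer $\pi^H$ of the representation generated by $g\otimes\chi_D$. So the Shintani lifts of the class are global theta lifts of vectors in $\pi^H$ for the space $(V',Q/m)$. By Waldspurger \cite{Wa80,Wa91}, they vanish when the central value of $L(g\otimes\chi_D,s)$ does.

The form $Q/m$ on $V'$ has determinant $-D$ modulo squares, whatever $m$ is. At almost all primes it is therefore equivalent to $D(b^2-ac)$. Scaling the ternary form by $D$ twists the Shimura correspondence by $\chi_D$. Hence the Shintani lifts lie in $\widetilde S(g\otimes\chi_D\otimes\chi_D)=\widetilde S(g)$. Since $S(f)^{(m)}=S(f)$, the pair $(\beta,\eta)$ is of type $(f,g)$, and Theorem~\ref{thm:main} applies.
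\end{proof}

\section{Cycle integrals of meromorphic Hilbert modular forms}\label{sec:mero}

Let $V=V_F$ for a real quadratic field $F$, and let $k\geq3$. Let $\omega$ be a meromorphic modular form of weight $k$ on $\cX$ which vanishes at the cusps. The polynomial $q_z^{k-2}$ is harmonic, so
\[
\underline\omega=\omega(z)\,q_z^{k-2}\,dz_1\wedge dz_2
\]
is a $2$-form with values in $W\otimes\C$. We assume that its poles lie on finitely many compact special curves $\cZ_i$, and that locally it is a sum of terms each having a simple pole along one branch $T_X$. Then $\underline\omega$ is integrable, and its derivative as a current is $2\pi i$ times the sum of its residues $\varrho_i$. These are holomorphic $1$-forms on the $\cZ_i$ with values in $W\otimes\C$, given by cusp forms of weight $2k-2$.

Write $\cX$ as a union of quotients $\Gamma_a\bs\IH^2$. For $N>0$ and $\phi\in\cS(V)^K$ the \emph{trace of cycle integrals} is
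\[
\tr_{N,\phi}(\omega)=\sum_a\ \sum_{\substack{\lambda\in\Gamma_a\bs V\\ Q(\lambda)=N}}\phi(a^{-1}\lambda)\int_{\Gamma_{a,\lambda}\bs C_\lambda}\omega(z)\,q_z(\lambda)^{k-2}\,dz_1\wedge dz_2 .
\]
We assume that the cycles which occur here do not meet the poles.

\begin{Theorem}\label{thm:mero}
Suppose that $\omega$ is orthogonal to cusp forms and that the $\varrho_i$ are of type $g\otimes\chi_D$. Let $\Omega\subset\C$ be the $\Qb$-span of their periods. Then
\[
\tr_{N,\phi}(\omega)\in\pi\Omega+\sum_f\mu_\C(f,g)\,\pi\Omega,
\]
where $f$ runs over a finite set of newforms of weight $k$ which does not depend on $N$. If $L(g\otimes\chi_D,s)$ vanishes at its centre, then $\tr_{N,\phi}(\omega)\in\pi\Omega$.
\end{Theorem}

\begin{proof}
There are no poles near the cusps. Integrating in $z_1$ from the cusp gives an invariant primitive of $\underline\omega$ there, which decays exponentially. Multiply it by a cutoff function and subtract the derivative of the product from $\underline\omega$. We obtain a compactly supported current $T$. By Stokes' theorem, $T$ and $\underline\omega$ have the same cycle integrals and the same integrals against the forms $\eta_{N,\phi}$.

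The current $T$ and the residues $2\pi i\varrho_i$ form, up to sign, a relative cycle for the map $\bigsqcup\cZ_i\to\cX$. By de Rham's theorem it is homologous to a pair $(B,\beta)$ consisting of a chain and its special boundary, with complex coefficients. The forms in \eqref{eq:JN} define a relative cocycle, so we may compute $J_N(B)$ with the currents. Let $v\to\infty$. The boundary terms tend to zero. The forms $\varphi_v(\lambda)$ concentrate on the cycles $C_\lambda$, near which $T$ is smooth. Hence
\[
J_N(B)=\pm\tr_{N,\phi}(\omega).
\]
Likewise, by \eqref{eq:etaintro}, each integral $\int_B\eta_{N',\phi}$ is a multiple of the Petersson product of $\omega$ with the cusp form $\omega_{N',\phi}$. Therefore $\pr\int_B\Theta=0$.

Choose a $\Qb$-basis $\beta_e$ of the homology classes of special boundaries of type $g\otimes\chi_D$ on the $\cZ_i$, and chains $B_e$ over $\Qb$ which they bound. In relative homology we have
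\[
B=B_0+\sum_ew_eB_e,\qquad w_e\in\pi\Omega,
\]
where $B_0$ is a cycle with complex coefficients. By Theorem~\ref{thm:chain}, the form $\int_{B_0}\Theta$ has constant term zero for every $\phi$, so it is a cusp form. It must then equal $-\sum_ew_e\pr\int_{B_e}\Theta$. Comparing coefficients gives
\begin{equation}\label{eq:trace}
\pm\tr_{N,\phi}(\omega)=\sum_ew_e\Big(J_N(B_e)-\int_{B_e}\eta_{N,\phi}\Big).
\end{equation}
The numbers $J_N(B_e)$ are algebraic. The form $\eta_{N,\phi}$ is a sum of elements of the spaces $\cR(f)$, for the finitely many packets that occur at the level of $\Theta(\tau,\phi)$. Theorem~\ref{thm:intro} now gives both assertions.
\end{proof}

\begin{Remark}
Suppose that we combine the traces using the rational principal part of a weakly holomorphic form of weight $2-k$, as in \cite{ADKS}. The same combination of the forms $\eta_{N,\phi}$ vanishes. By \eqref{eq:trace}, the combination of traces lies in $\pi\Omega$. The elements $\mu(f,g)$ account for what is lost in passing to these combinations.
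\end{Remark}

\end{document}
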